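\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\tl}{\tilde\lambda}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\scc}{\mathsf{c}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\sss}{\mathsf{s}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}

\title{Loop equations for random orthogonal representations of surface groups and GOE statistics on closed hyperbolic surfaces}
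\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Laplacian on a random flat orthogonal bundle of rank $N$ over a fixed closed hyperbolic surface. The holonomy is a tuple of Haar-distributed orthogonal matrices conditioned on the surface relation. We show that as $N\to\infty$, at every energy above $1/4$, the local eigenvalue statistics converge to those of the Gaussian orthogonal ensemble. For unitary bundles they converge to those of the Gaussian unitary ensemble.

The proof rests on an integration by parts formula on the representation variety. It also gives a local law on the optimal scale and the equidistribution of individual eigenfunctions.
\end{abstract}

\section{Introduction}

A tuple of independent Haar-distributed matrices is a random representation of a free group. The limits of its traces were found in \cite{Voi}, and their fluctuations are described by second-order freeness \cite{MSS}. For orthogonal matrices \cite{Red,MP}, the covariance acquires a second family of terms, in which one of the two traces is transposed. This is the macroscopic form of the difference between Dyson's classes $\beta=1$ and $\beta=2$.

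The same dichotomy is expected on the scale of individual eigenvalues. It has been proved for sums of randomly rotated matrices \cite{CL}, and recently for noncomposite polynomials in Wigner matrices \cite{GHW}. GOE statistics for random regular graphs of fixed degree are obtained in \cite{OAI}. In each of these models the limiting object is a free product or a tree.

Much of the interest in such results comes from the conjecture of \cite{BGS} that Laplacians on chaotic manifolds have random matrix statistics. For random closed hyperbolic surfaces, and for random covers of a fixed one, the variance of smooth linear statistics is known to approach its random matrix value in a double limit \cite{Rud,Nau}. These are second-order statements, and each spectral window contains a diverging number of eigenvalues. For random representations of a surface group in $SU(N)$, the first-order limit was found in \cite{Mag}. We know of no model of Laplacians on closed hyperbolic surfaces for which the local eigenvalue statistics have been shown to be those of a random matrix.

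We prove this for random flat bundles. Let $X$ be any closed orientable hyperbolic surface, of genus $g$. Let $\rho$ be a random representation of $\pi_1(X)$ in $SO(N)$ or $U(N)$, with the Atiyah--Bott--Goldman law, and let $\lambda_j$ be the eigenvalues of the Laplacian twisted by $\rho$. We show (Theorem~\ref{main}) that for every $E=\frac14+r^2$ with $r>0$, the points
\[N(g-1)\tanh(\pi r)\,(\lambda_j-E)\]
converge as $N\to\infty$ to the $\mathrm{Sine}_1$ process in the orthogonal case, and to the $\mathrm{Sine}_2$ process in the unitary case, with unit intensity. No surface is excluded and there is no averaging in $E$. The limit is one of large rank at fixed energy; the conjecture of \cite{BGS}, which concerns high energy at fixed rank, is not addressed.

The last step of the proof is the characterization of sine processes by loop equations in \cite{BH}. The route to it, through a local law and a two-resolvent estimate, is the one followed in \cite{GHW}. The use of two resolvents to control eigenvector overlaps goes back to \cite{CES}, and we use the recursive moment method of, e.g., \cite{HKR}. Two further things are needed for a surface. The generators cannot be varied independently, so the Schwinger--Dyson equations of the free group are not available. We construct nonlocal vector fields which preserve the relation, and obtain a radiation condition at the boundary of the hyperbolic plane. The linearization of this condition is infinite-dimensional, and we reduce it to a scalar eigenvalue equation on $X$. That computation is related to the Patterson--Sullivan distributions of \cite{AZ}.

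Section~\ref{notation} fixes notation and states the criterion of \cite{BH}. Section~\ref{ibp} contains the integration by parts formula, and Section~\ref{words} uses it to bound traces of long words. The linearized equations are solved in Section~\ref{linear}. We prove the local law in Section~\ref{local} and estimate overlaps of eigenfunctions in Section~\ref{overlaps}. In Section~\ref{statistics} we derive the loop equations and the main theorem.

\section{Notation}\label{notation}

The surface $X$ and the energy $E=\frac14+r^2>\frac14$ are fixed, and $N$ is large. Constants $C,c>0$ and those implied by $\lesssim$ may depend on $X$ and $E$. We write $\tr=N^{-1}\Tr$. For an operator $Y$ between Hilbert spaces, $\|Y\|$ is the operator norm and $\|Y\|_2=(N^{-1}\Tr Y^*Y)^{1/2}$. We set
\[t=\lceil(\log N)^2\rceil,\qquad L=t^2.\]

\begin{definition}
A quantity is \emph{moderate} if it is bounded by a fixed power of $\log N$, and \emph{negligible} if it is $O(N^{-C})$ for every $C$. We write $Z\prec\Phi$, or $Z=O_\prec(\Phi)$, if for all $\epsilon,C>0$ and large $N$,
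\[\mathbb{P}(|Z|>N^\epsilon\Phi)\le\exp(-(\log N)^C).\]
\end{definition}

Uniform bounds of this kind survive a union over a family whose cardinality has moderate logarithm.

\subsection{Random Representations}

Write $X=\Gamma\backslash\HH$, of area $|X|=4\pi(g-1)$, and fix a point $o$ in a bounded fundamental domain $\mathcal F$. Let $\FF$ be the free group on $S=\{\sa_1,\sbb_1,\dots,\sa_g,\sbb_g\}$, so that $\Gamma$ is its quotient by $\sr=[\sa_1,\sbb_1]\cdots[\sa_g,\sbb_g]$. Let $\Gamma_1$ be generated by $\sa_1,\sbb_1$ and $\Gamma_2$ by the other letters. These groups are free, and $\Gamma=\Gamma_1*_{\langle\scc\rangle}\Gamma_2$ with $\scc=[\sa_1,\sbb_1]$.

We give the letters of $\Gamma_1$ length $g-1$ and the others length $1$, so that $\scc$ has the same length in both factors. The length of $\gamma\in\Gamma$ is comparable to $d(o,\gamma o)$.

Let $\GG=SO(N)$ and $\beta=1$, or $\GG=U(N)$ and $\beta=2$. Put $\kappa=2-\beta$. Let $\GG'$ be $SO(N)$ or $SU(N)$ respectively, and let $\mathfrak g,\mathfrak g'$ be the Lie algebras. For $U\in\GG^S$ and $w\in\FF$, let $U_w$ be the value of the word.

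\begin{definition}
Let $H_\epsilon$ be the heat kernel of $\GG'$, and let $\mu_\epsilon$ be the probability measure on $\GG^S$ proportional to $H_\epsilon(U_\sr)\,dU$. The random representation $\rho\in\mathrm{Hom}(\Gamma,\GG)$ has law $\mu=\lim_{\epsilon\to0}\mu_\epsilon$.
\end{definition}

The limit exists, and it induces the normalized symplectic volume of Atiyah, Bott and Goldman on the moduli space \cite{Wit,Sen}. (For $U(N)$, $\rho$ is a random $SU(N)$ representation times an independent uniform character.) Our proofs apply to any weak limit point of the $\mu_\epsilon$.

For a suitable invariant inner product, an orthonormal basis $(K_\alpha)$ of $\mathfrak g$ satisfies
\begin{equation}\label{casimir}
\sum_\alpha K_\alpha AK_\alpha=-\Tr A+\kappa A^T,\qquad \sum_\alpha\Tr(K_\alpha Y)K_\alpha=-\hat Y,\qquad \hat Y:=Y-\kappa Y^T.
\end{equation}

\subsection{Twisted Laplacians}

Let $\mathcal H$ be the space of $\psi:\HH\to\CC^N$ with $\psi(\gamma x)=\rho(\gamma)\psi(x)$ and $\int_{\mathcal F}|\psi|^2<\infty$. The Laplacian $\Delta\ge0$ on $\mathcal H$ has eigenvalues $\lambda_j$ and orthonormal eigenfunctions $\psi_j$, taken real if $\beta=1$. Put
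\[R=R_z=(\Delta-z)^{-1},\qquad \tl_j=N(\lambda_j-E).\]
Its heat kernel is dominated by the scalar one, so for every $\rho$,
\begin{equation}\label{weyl}
\#\{j:\lambda_j\le\lambda\}\lesssim N(1+\lambda).
\end{equation}

A \emph{test function} is a measurable $b:\HH\to\CC$ with $|b|\le1$, supported in a unit ball $B(y_b,1)$. We define $\iota_b:\CC^N\to\mathcal H$ and $e_a:\mathcal H\to\CC^N$ by
\[\iota_b(x)=\sum_\gamma b(\gamma^{-1}x)\rho(\gamma),\qquad e_a\psi=\int_\HH a\psi .\]
These maps are bounded uniformly over test functions, and $e_a=\iota_{\bar a}^*$. For an operator $T$ on $\mathcal H$ we write
\[T[a,b]=e_aT\iota_b,\qquad T[x,b]=(T\iota_b)(x),\]
and similarly $T[a,y]$. The normalized traces of these matrices define a distribution $\langle T\rangle$ on $\HH\times\HH$, invariant under the diagonal action of $\Gamma$. We put $\varphi_z=\langle R_z\rangle$. Such kernels are composed like operators on $\HH$, and $I$ is the identity kernel.

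For bounded $z$ we have the interior estimate
\begin{equation}\label{elliptic}
\sup_{B(x,1)}(|f|+|\nabla f|)\lesssim\|f\|_{L^1(B(x,2))}+\|(\Delta-z)f\|_{L^\infty(B(x,2))}.
\end{equation}
Applying it to linear functionals of a matrix-valued function shows that $R[x,b]$ and its gradient are $O(1+\|R\iota_b\|)$, uniformly in $x$. The same holds with $\|\cdot\|_2$ on both sides.

\subsection{The Hyperbolic Plane}

We use standard facts about the Green function and Poisson kernel of $\HH$; see, e.g., the introduction to \cite{Hel}. Let $G_z$ be the kernel of $(\Delta-z)^{-1}$ on $L^2(\HH)$, and let $G^\pm=G_{E\pm i0}$. For $z$ near $E$ and $d=d(x,y)\ge1$, the function $G_z$ and its gradient are $O(e^{-d/2})$. The difference $G_{E\pm i\eta}-G^\pm$ and its gradient are $O(\eta\,d\,e^{-d/2})$. Moreover
\begin{equation}\label{plancherel}
G^\pm=G^0\pm i\pi\mathsf n\,\omega,\qquad \mathsf n=(g-1)\tanh\pi r,
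\end{equation}
where $G^0$ is real and $\omega$ is the spherical function with eigenvalue $E$, normalized by $\omega(x,x)=1/|X|$.

Fix a smooth real radial kernel $k$ of small support, whose spherical transform satisfies $\hat k(E)=1$ and $\hat k\ge\frac12$ on $[0,E+1]$. Put $k_x=k(x,\cdot)$. Then $e_{k_x}\psi_j=\hat k(\lambda_j)\psi_j(x)$.

Fix a smooth partition of unity $\chi_\gamma=\chi(\gamma^{-1}\cdot)$, $\gamma\in\Gamma$, with $\chi$ compactly supported. For $m\in\HH$, let $p_m$ be a conformal map of $\HH$ onto the unit disc with $p_m(m)=0$. Put
\[\tilde p_m=\sum_\gamma p_m(\gamma o)\chi_\gamma,\qquad J_m=[\tilde p_m,\Delta].\]
The function $p_m-\tilde p_m$, its first two derivatives, and the coefficients of the first-order operator $J_m$ are all $O(e^{-d(m,\cdot)})$. The resolvent identity gives the \emph{radiation condition}
\begin{equation}\label{radiation}
\tilde p_mG-G\tilde p_m+GJ_mG=0
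\end{equation}
for $G=G_z$. By dominated convergence it also holds for $G=G^\pm$.

\subsection{Loop Equations}

A Nevanlinna function is \emph{particle-generated} if its representing measure is a locally finite sum of unit point masses. It is extended to the lower half-plane by reflection. The following is a special case of the bulk convergence criterion in Section~1.1 of \cite{BH}.

\begin{theorem}[Bourgade, Huang]\label{BH}
Let $\beta>0$ be rational. Let $s_N$ be random particle-generated Nevanlinna functions whose values have moments of all orders. Suppose that for each $n\ge0$, uniformly for $\zeta,\zeta_1,\dots,\zeta_n$ in compact subsets of $\CC\setminus\mathbb R$,
\begin{multline*}
\E\Big[\Big(s_N(\zeta)^2+1+\frac{2-\beta}{\beta}s_N'(\zeta)\Big)\prod_js_N(\zeta_j)\\
+\frac2\beta\sum_j\partial_{\zeta_j}\frac{s_N(\zeta)-s_N(\zeta_j)}{\zeta-\zeta_j}\prod_{l\ne j}s_N(\zeta_l)\Big]\to0 .
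\end{multline*}
Then the poles of $s_N$ converge in distribution, in the vague topology, to the $\mathrm{Sine}_\beta$ process of intensity $1/\pi$.
\end{theorem}

\section{Integration by Parts for Surface Groups}\label{ibp}

\begin{lemma}\label{marginal}
If an event $B$ depends only on the generators of $\Gamma_1$, or only on those of $\Gamma_2$, then $\mu(B)\lesssim\mathrm{Haar}(B)^{1/4}$.
\end{lemma}
\begin{proof}
By Frobenius' formula, the Fourier coefficient of the law $q$ of a commutator, at an irreducible representation of dimension $d$, is $d^{-2}$ times the identity. The group $\GG'$ has at most $n$ irreducible representations of dimension at most $n$ \cite{GLM}. The Hausdorff--Young inequality therefore gives
\[\|q\|_{7/3}\le\Big(\sum d^{-3/2}\Big)^{4/7}\lesssim1 .\]
The same bound holds for convolutions of $q$ with probability measures.

The normalizing constant of $\mu_\epsilon$ is a sum of positive terms over irreducible representations, and the trivial one contributes $1$. Let $q_B$ be the density, on the event $B$, of the part of $U_\sr$ belonging to the factor in question. Then $\|q_B\|_1=\mathrm{Haar}(B)$ and $\|q_B\|_{7/3}\lesssim1$. H\"older's inequality and interpolation give
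\[\mu_\epsilon(B)\lesssim\|q_B\|_{7/4}\lesssim\mathrm{Haar}(B)^{1/4}.\]
This passes to the limit for open $B$, and hence for all $B$.
\end{proof}

We describe a tangent vector to $\GG^S$ by $\xi\in\mathfrak g^S$, where $\dot U_\sss=\xi_\sss U_\sss$. Then $\dot U_w=\xi(w)U_w$, where
\[\xi(w)=\sum_\sss\Ad(\partial_\sss w)\xi_\sss .\]
Here $\partial_\sss w\in\mathbb Z\FF$ is the Fox derivative, a signed sum of prefixes of $w$, and $\Ad$ is extended linearly. We use the same formula for $\xi\in M_N(\CC)^S$, and put $\|\xi\|_2=\sum_\sss\|\xi_\sss\|_2$.

For $\theta\in(\CC\FF)^S$ and a matrix $K$, let
\[\theta K=(\Ad(\theta_\sss)K)_\sss,\qquad \theta(w)=\sum_\sss(\partial_\sss w)\theta_\sss,\qquad D\theta=\theta(\sr).\]
For $f\in\CC\FF$, let $D_1^*f$ have components $(\partial_\sss\sr)^*f$ for $\sss=\sa_1,\sbb_1$, and zero otherwise. We have
\begin{equation}\label{fox}
\partial_{\sa_1}\sr=1-\sx,\qquad\partial_{\sbb_1}\sr=(1-\sy)\sa_1,\qquad \sx=\sa_1\sbb_1\sa_1^{-1},\quad\sy=\sx\sa_1^{-1}\sx^{-1}.
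\end{equation}
The elements $\sx,\sy$ form a free basis of $\Gamma_1$. The map $DD_1^*$ is left multiplication by
\[\mathsf L=4-\sx-\sx^{-1}-\sy-\sy^{-1}.\]
Let $\mathrm{gap}(U)$ be the least eigenvalue of $\Ad(\mathsf L)$ on $\mathfrak g'$.

\begin{lemma}\label{gap}
$\mu(\mathrm{gap}<\frac12)\lesssim e^{-cN}$.
\end{lemma}
\begin{proof}
Under Haar measure, $U_\sx$ and $U_\sy$ are independent and Haar-distributed. Independent Haar unitary or orthogonal matrices are strongly asymptotically free in the representation on $\mathfrak g'$ \cite{BC}. So $\mathrm{gap}$ converges in probability to $4-2\sqrt3>\frac12$; conditioning on the determinants does not affect this.

The function $\mathrm{gap}$ is $O(1)$-Lipschitz in the Hilbert--Schmidt metric. Concentration on $\GG'$ \cite[Theorem~4.4.27]{AGZ} gives the bound under Haar measure, and Lemma~\ref{marginal} transfers it to $\mu$.
\end{proof}

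\begin{definition}
We call $\theta^0\in(\CC\FF)^S$ \emph{admissible} if its $\ell^1$ norm and the lengths of its words are moderate. Its \emph{correction} is
\begin{equation}\label{correction}
\theta=\theta^0-\frac18D_1^*\sum_{j<t}(1-\mathsf L/8)^jD\theta^0 .
\end{equation}
\end{definition}

Since $1-\mathsf L/8$ is a probability measure, $\|\theta\|_1\lesssim t\|\theta^0\|_1$. Word lengths increase by $O(t)$, so $\theta$ is again admissible.

The functions we differentiate are defined on $\mathrm{Hom}(\Gamma,\GG)$, and are smooth on the submanifold where $\mathrm{gap}>0$. The differential of such a function $F$ will always be given by a formula which is complex linear in $\xi\in M_N(\CC)^S$. We denote this extension by $\partial F(\xi)$. For matrix-valued $Y$, put
\[\mathcal D_\theta Y=-N^{-2}\sum_\alpha\Tr\big(K_\alpha\,\partial Y(\theta K_\alpha)\big).\]
By \eqref{casimir}, a term $AKB$ in $\partial Y(\theta K)$ contributes
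\begin{equation}\label{split}
\tr A\,\tr B-\kappa N^{-1}\tr(A^TB)
\end{equation}
to $\mathcal D_\theta Y$.

\begin{proposition}\label{prop:ibp}
Let $\theta$ be the correction of an admissible element. There is a matrix $\Xi$, a linear combination with moderate total weight of unitary conjugates of the matrices
\begin{equation}\label{xi}
(\Tr U_u^{-1})U_u-(\Tr U_u)U_u^{-1}+\kappa(U_u^{-2}-U_u^2),
\end{equation}
where $u$ ranges over prefixes of words of $\theta$, with the following property. If $Y$ and $\partial Y$ are bounded by a fixed power of $N$, then for every $F$ and every $C$,
\begin{multline}\label{eq:ibp}
\Big|\E\Big[F\,\mathcal D_\theta Y+N^{-2}\partial F(\theta\hat Y)+N^{-1}F\tr(\hat Y\Xi)\Big]\Big|\\
\lesssim N^{-C}\,\E\big(|F|+\|\partial F\|\big)+e^{-cN}\sup\big(|F|+\|\partial F\|\big).
\end{multline}
\end{proposition}

The matrix \eqref{xi} vanishes when $u$ is trivial in $\Gamma$.

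\begin{proof}
Work on the open subset of $\GG^S$ where $\mathrm{gap}>\frac14$. Each $\partial_\sss\sr$ has coefficient sum zero, so $\Ad(D\theta^0)K\in\mathfrak g'$ for $K\in\mathfrak g$. On $\mathfrak g'$, the operator $\Ad(1-\mathsf L/8)$ has norm at most $31/32$. We may therefore put $t=\infty$ in \eqref{correction} and obtain a smooth vector field $V_K$. It differs from $\theta K$ by a negligible amount in $C^1$.

By construction $V_K(\sr)=0$, so $V_K$ is tangent to every level set of $U_\sr$. For $f$ compactly supported in our open set, it follows that
\[\int(V_Kf+f\operatorname{div}V_K)\,d\mu_\epsilon=0,\]
where the divergence is taken with respect to Haar measure. The same then holds for $\mu$.

Take $K=K_\alpha$ and $f=\varrho\,F\Tr(K_\alpha Y)$, extended smoothly off $\mathrm{Hom}(\Gamma,\GG)$. Here $\varrho$ is a cutoff supported in $\{\mathrm{gap}>\frac14\}$, equal to $1$ on $\{\mathrm{gap}\ge\frac12\}$, with polynomially bounded derivative. Sum over $\alpha$ and use \eqref{casimir}. Replacing $V_K$ by $\theta K$ gives the first error in \eqref{eq:ibp}. Removing $\varrho$ gives the second, by Lemma~\ref{gap}.

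It remains to see that $\operatorname{div}(\theta K)=\Tr(K\Xi)$. A word $w$ in $\theta_\sss$ contributes its coefficient times
\[\sum_\alpha\big\langle K_\alpha,[\Ad(\partial_\sss w)K_\alpha,\Ad_wK]\big\rangle .\]
A prefix $u$ in $\partial_\sss w$ thus contributes a constant multiple of
\[\Tr\Big(\Ad_wK\sum_\alpha[K_\alpha,\Ad_uK_\alpha]\Big).\]
By \eqref{casimir}, the inner sum is \eqref{xi}.
\end{proof}

Under Haar measure on $\GG^S$, the same identity holds exactly and with no correction. If $\theta$ has a single nonzero component, equal to $1$, then $\Xi=0$.

\begin{corollary}\label{moments}
Let $Z$, $\partial Z$, $Y$, $\partial Y$ be bounded by a power of $N$, and let $\Phi\ge N^{-C}$ be deterministic. Suppose that
\[\mathcal D_\theta Y-Z\prec\Phi,\qquad N^{-1}\|Y\|_2\|\Xi\|\prec\Phi,\qquad\|Y\|_2\sup_{\|\xi\|_2\le1}|\partial Z(\xi)|\prec N^2\Phi^2 .\]
Then $Z\prec\Phi$.
\end{corollary}
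\begin{proof}
Take $F=Z^{n-1}\bar Z^n$ in \eqref{eq:ibp}, where $n$ is the integer part of a power of $\log N$. The exceptional events have probability smaller than $N^{-Cn}$ for every $C$. Hence
\[\E|Z|^{2n}\le N^\epsilon\Phi\,\E|Z|^{2n-1}+N^{2\epsilon}\Phi^2\,\E|Z|^{2n-2}+\Phi^{2n}.\]
By H\"older's inequality, $(\E|Z|^{2n})^{1/2n}\le3N^\epsilon\Phi$. Markov's inequality completes the proof.
\end{proof}

\section{Traces of Long Words}\label{words}

Applied to a word, $\mathcal D_\theta$ returns a multiple of its trace together with products of traces of simpler words. We first check that the multiple is not too small.

\begin{lemma}\label{flow}
Let $f\in\Gamma_1\setminus\langle\scc\rangle$ have length at most $\ell$. Let $\theta$ be the correction of $\theta^0=((\partial_\sss f)^*)_\sss$. Then the coefficient of $1$ in $\theta(f)$ is at least $c/\ell$.
\end{lemma}
\begin{proof}
We work in $\ell^2(\Gamma_1)^2$, where $D_1^*$ is the adjoint of $D$ and $0\le D_1^*D\le8$. The coefficient is
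\[\langle\theta^0,(1-D_1^*D/8)^t\theta^0\rangle .\]
This is at least the squared norm of the projection of $\theta^0$ onto $\ker D$.

By \eqref{fox}, $D_1^*$ is the gradient on the Cayley tree of $\Gamma_1$ with respect to $\sx,\sy$, and $D$ is the divergence. Since $\theta^0$ is integer-valued and supported in a ball of radius $O(\ell)$, we have $\theta^0=D_1^*h$. Here $h$ is an integer-valued function, constant on each branch outside that ball.

Suppose these constants all agree. We may then take $h$ finitely supported, and
\[f-1=\sum_\sss(\partial_\sss f)(\sss-1)=h^*(\scc-1).\]
Projecting to $\CC[\Gamma_1/\langle\scc\rangle]$ gives $f\in\langle\scc\rangle$, a contradiction.

So two branches carry different values. Consider the unit flow which comes in from infinity evenly through one of them, follows a path, and goes out evenly through the other. It lies in $\ker D$ and has squared norm $O(\ell)$. Its pairing with $\theta^0$ has modulus at least $1$.
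\end{proof}

\begin{proposition}\label{traces}
For any moderate $\ell$, the maximum of $|\tr\rho(\gamma)|$ over $\gamma\ne1$ of length at most $\ell$ is $O_\prec(N^{-1})$. Consequently $\|\Xi\|\prec1$ in Proposition~\ref{prop:ibp}.
\end{proposition}
\begin{proof}
We first work under Haar measure. Let $w\ne1$ be cyclically reduced. After inverting and rotating it, we may assume that it begins with some $\sss\in S$. Take $\theta_\sss=1$ and the other components zero. By \eqref{split} and Corollary~\ref{moments},
\[\tr U_w+\sum_u\pm\tr U_u\,\tr U_{u^{-1}w}\prec N^{-1},\]
where $u$ ranges over certain nonempty proper prefixes of $w$. These bounds hold simultaneously for all $w$ of moderate length.

In each product one of the two words has at most half the length of $w$. We keep that factor and bound the other by $1$. After $O(\log\ell)$ iterations we have lost a factor $\ell^{O(\log\ell)}=N^{o(1)}$. By Lemma~\ref{marginal}, this proves the claim for elements of $\Gamma_1$ and of $\Gamma_2$.

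Any other conjugacy class contains a word
\[w=f_1h_1\cdots f_nh_n,\qquad f_j\in\Gamma_1\setminus\langle\scc\rangle,\quad h_j\in\Gamma_2\setminus\langle\scc\rangle .\]
Reducing a word to this form increases neither its length nor its number of syllables from $\Gamma_2$. Let $\theta$ be given by Lemma~\ref{flow} with $f=f_1$. It involves only $\Gamma_1$, so $\|\Xi\|\prec1$. Write $\theta(f_j)=\sum_{u\in\Gamma_1}c_{j,u}u$. Corollary~\ref{moments} gives
\[\sum_{j,u}c_{j,u}\,\tr\rho(f_1h_1\cdots f_{j-1}h_{j-1}u)\,\tr\rho(u^{-1}f_jh_j\cdots f_nh_n)\prec N^{-1}.\]
The terms with $j=1$ sum to $c_{1,1}\tr\rho(w)+O_\prec(N^{-1})$, and $c_{1,1}\gtrsim1/\ell$.

For $j\ge2$, both words are nontrivial by the normal form theorem for amalgamated products. They have length $O(\ell+t)$, and one of them has at most $n/2$ syllables from $\Gamma_2$. We iterate $O(\log n)$ times as before. All lengths stay below $C^{\log n}(\ell+t)$, which is moderate, and the total loss is again $N^{o(1)}$.
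\end{proof}

\section{The Linearized Equations}\label{linear}

A \emph{weight} is a nondecreasing function $\tau$ on $[0,\infty)$ with $\tau(0)=1$ and $\tau(d+d')\le e^{d'/10}\tau(d)$. For a $\Gamma$-invariant kernel $\delta$, put
\[\|\delta\|_\tau=\sup_{x,b}\frac{|\delta(x,b)|+|\delta(b,x)|}{\tau(d(x,y_b))},\]
where $b$ ranges over test functions. We write $\|\delta\|_\infty$ when $\tau\equiv1$. For signs $\sigma,\sigma'$, let
\[\mathcal L^{\sigma\sigma'}_m\delta=\tilde p_m\delta-\delta\tilde p_m+G^\sigma J_m\delta+\delta J_mG^{\sigma'} .\]
We measure the failure of the linear equations by
\begin{align*}
\mathcal E(\delta)&=\|(\Delta-E)\delta\|_\tau+\|\delta(\Delta-E)\|_\tau,\\
\mathcal R(\delta)&=\sup\frac{|\mathcal L^{\sigma\sigma'}_m\delta(k_x,k_y)|}{\tau(d(x,y))} .
\end{align*}
The supremum is over triples with $d(m,x),d(m,y)\le\frac12d(x,y)+1$.

Subtracting the two cases of \eqref{radiation} shows that $\mathcal L_m^{+-}\omega=\mathcal L_m^{-+}\omega=0$. We show that there are no other solutions.

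\begin{lemma}\label{kernel}
Let $\delta$ be a smooth $\Gamma$-invariant function on $\HH\times\HH$, with $|\delta(x,y)|\lesssim e^{d(x,y)/10}$, which is an $E$-eigenfunction in each variable. Suppose that for every $m$, $\mathcal L_m^{\sigma\sigma'}\delta$ vanishes near $(m,m)$. Then $\delta=0$ if $\sigma=\sigma'$, and $\delta\in\CC\omega$ otherwise.
\end{lemma}
\begin{proof}
Fix $m$, and identify $\HH$ with the disc by $p=p_m$. Let $f$ be an eigenfunction with $|f|\lesssim e^{d(m,\cdot)/10}$. Then $\Pi^\sigma f=\tilde p_mf+G^\sigma J_mf$ is again an eigenfunction. Green's formula gives
\begin{equation}\label{green}
\Pi^\sigma f(x)=\lim_{T\to\infty}\oint_{\partial B(m,T)}\Big(G^\sigma(x,\cdot)\,\partial_T(pf)-pf\,\partial_TG^\sigma(x,\cdot)\Big).
\end{equation}
We have replaced $\tilde p_m$ by $p$ here, since their difference contributes $O(e^{-2T/5})$. Thus $\Pi^\sigma$ raises angular frequency by one.

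Let $P(x,\phi)$ be the Poisson kernel, and put
\[f_n^\nu(x)=\frac1{2\pi}\int P(x,\phi)^\nu e^{in\phi}\,d\phi .\]
This is an eigenfunction with eigenvalue $\nu(1-\nu)$ and angular frequency $n$. If $\operatorname{Re}\nu>0$, it vanishes at $m$ to order exactly $|n|$, so it spans the eigenfunctions of that frequency.

Let $\nu=\frac12-\sigma ir$. At the point with polar coordinates $(T,\phi)$, we have
\begin{align*}
G^\sigma(x,\cdot)&=Ce^{-\nu T}P(x,\phi)^\nu+o(e^{-T/2}),\\
f_n^\nu&=\big(C'e^{-(1-\nu)T}+C_ne^{-\nu T}\big)e^{in\phi}+o(e^{-T/2}).
\end{align*}
These expansions may be differentiated in $T$, and $C'$ does not depend on $n$. The term with $C_n$ cancels in \eqref{green}, so $\Pi^\sigma f_n^\nu=C''f_{n+1}^\nu$ with $C''$ independent of $n$. The same computation with $p$ replaced by $1$ gives $f_n^\nu=C''f_n^\nu$. Hence $C''=1$.

Let $\nu'=\frac12-\sigma'ir$, and expand
\[\delta(x,y)=\sum_{n,l}\delta_{n,l}f_n^\nu(x)f_l^{\nu'}(y).\]
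Since $J_m$ is antisymmetric, $\mathcal L_m^{\sigma\sigma'}\delta=\Pi_x^\sigma\delta-\Pi_y^{\sigma'}\delta$. Its vanishing says that $\delta_{n-1,l}=\delta_{n,l-1}$, so $\delta_{n,l}=c_{n+l}$ for some sequence $c$.

Comparing Fourier coefficients in $P^\nu P^{\nu'}=P^{\nu+\nu'}$, we find that $F(x)=\delta(x,x)$ has the same Taylor series at $m$ as the formal sum $\sum_jc_jf_j^{\nu+\nu'}$. Only finitely many terms contribute to each Taylor coefficient. In particular,
\[\Delta F=(\nu+\nu')(1-\nu-\nu')F\]
at $m$, and hence everywhere.

Now $F$ is a function on the compact surface $X$. If $\sigma=\sigma'$, the eigenvalue is $4r^2\pm2ir$, which is not real, so $F=0$. If $\sigma\ne\sigma'$, then $F$ is harmonic and so constant; subtracting a multiple of $\omega$, we may again assume $F=0$. Since $\operatorname{Re}(\nu+\nu')=1$, all $c_j$ then vanish.
\end{proof}

\begin{proposition}\label{stability}
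Let $\|\delta\|_\tau<\infty$. There is $c_0\in\CC$, equal to $0$ if $\sigma=\sigma'$, such that
\[\|\delta-c_0\omega\|_\tau\lesssim\mathcal E(\delta)+\mathcal R(\delta).\]
The implied constant does not depend on the weight.
\end{proposition}
\begin{proof}
If $\sigma\ne\sigma'$, we subtract a multiple of $\omega$ so that $\delta(k_o,k_o)=0$.

By the mean value property, $P_0=G^+-kG^+$ is a compactly supported integrable radial kernel, and $(\Delta-E)P_0=I-k$. Hence
\begin{equation}\label{smooth}
\|\delta-k\delta k\|_\tau\lesssim\mathcal E(\delta).
\end{equation}

Let $d=d(x,y)$ be large, and let $m$ be the midpoint of $x$ and $y$. Then $|p_m(x)-p_m(y)|\ge1$. On the supports of $k_x$ and $k_y$, the function $\tilde p_m$ is within $O(e^{-d/2})$ of these two values. Moreover
\[|\delta J_mG^{\sigma'}(k_x,k_y)|\lesssim\tau(d)\|\delta\|_\tau\int e^{-d(m,v)}e^{-2d(v,y)/5}\,dv .\]
The integral is a convolution of a function in $L^{3/2}$ with one in $L^3$, so it tends to $0$ as $d\to\infty$. The term $G^\sigma J_m\delta$ is similar. Thus
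\[|\delta(k_x,k_y)|/\tau(d)\le\mathcal R(\delta)+o(1)\|\delta\|_\tau .\]
Together with \eqref{smooth}, this gives a constant $d_0$ such that
\begin{equation}\label{near}
\|\delta\|_\tau\lesssim\sup_{d(x,y)\le d_0}|\delta(k_x,k_y)|+\mathcal E(\delta)+\mathcal R(\delta).
\end{equation}

If the proposition fails, there are kernels $\delta_n$ and weights $\tau_n$ with $\|\delta_n\|_{\tau_n}=1$ and $\mathcal E(\delta_n)+\mathcal R(\delta_n)\to0$. The functions $k\delta_nk$ are locally equicontinuous, so a subsequence converges locally uniformly. The limit is nonzero by \eqref{near} and the compactness of $X$.

By \eqref{smooth} and dominated convergence, the limit satisfies the hypotheses of Lemma~\ref{kernel}. When $\sigma\ne\sigma'$ it also vanishes at $(o,o)$. It is therefore zero, a contradiction.
\end{proof}

From now on we use the weight
\[\tau(d)=\exp\big(\max(d-L,0)/10\big).\]
Any quantity bounded by a power of $N$ is negligible relative to $\tau(d)$ when $d\ge3L/2$. So $\mathcal E$ and $\mathcal R$ need only be estimated for $d(x,y)\le3L/2$. By invariance we may also take $x\in\mathcal F$.

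\section{The Local Law}\label{local}

We first differentiate the resolvent. Fix a shortest word for each element of $\Gamma$. For $\xi\in M_N(\CC)^S$, put
\begin{gather*}
u_\xi=\sum_\gamma\chi_\gamma\,\xi(\gamma),\qquad \mathcal W_\xi=\sum_{\gamma,\gamma'}\chi_\gamma\,d\chi_{\gamma'}\Ad_\gamma\xi(\gamma^{-1}\gamma'),\\
J_\xi\psi=2\langle\mathcal W_\xi,d\psi\rangle-(d^*\mathcal W_\xi)\psi .
\end{gather*}
The form $\mathcal W_\xi$ is equivariant, so $J_\xi$ acts on $\mathcal H$.

Suppose $\xi$ is tangent to $\mathrm{Hom}(\Gamma,\GG)$. Then $u_\xi(\gamma x)=\xi(\gamma)+\Ad_\gamma u_\xi(x)$, $\mathcal W_\xi=du_\xi$, and $J_\xi=[u_\xi,\Delta]$. If $\psi=R\iota_b$, then $\dot\psi-u_\xi\psi$ is equivariant. Applying $\Delta-z$ to it, we find
\begin{equation}\label{derivative}
\partial R(x,y)(\xi)=u_\xi(x)R(x,y)-R(x,y)u_\xi(y)+(RJ_\xi R)(x,y).
\end{equation}
We take this as the definition of $\partial R$ for all $\xi$.

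We regard $\theta\in(\CC\FF)^S$ as a function on the edges of the Cayley graph of $\Gamma$. Its value on the edge from $\gamma$ to $\gamma\sss$ is the coefficient of $\gamma^{-1}$ in the image of $\theta_\sss$ in $\CC\Gamma$. Define a scalar function $p_\theta$ and a scalar operator $J_\theta$ on $\HH$ by the formulas for $u_\xi$ and $J_\xi$, with two substitutions:
\begin{itemize}
\item $\xi(\gamma)$ is replaced by the sum of $\theta$ along the chosen path from $1$ to $\gamma$;
\item $\Ad_\gamma\xi(\gamma^{-1}\gamma')$ is replaced by its sum along the chosen path from $\gamma$ to $\gamma'$.
\end{itemize}
The operator $J_\theta$ is antisymmetric, and $J_{\theta K}=\sum_\gamma(\Ad_\gamma K)\,\gamma J_\theta\gamma^{-1}$.

Let $\theta$ be admissible, and let $a,b$ be test functions at moderate distance from $o$. Unfolding the integral over $X$ in \eqref{derivative} gives
\begin{multline}\label{unfold}
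\partial R[a,b](\theta K)=\int_\HH R[a,v]\,K\,J_\theta R[v,b]\,dv\\
+\sum_\gamma\Big((\Ad_\gamma K)R[u_\gamma a,b]-R[a,u_\gamma b]\Ad_\gamma K\Big).
\end{multline}
Here the $u_\gamma$ are scalar functions with $u_1=p_\theta$. On the supports of $a$ and $b$, only $\gamma$ of moderate length occur, and $\sum_\gamma\sup|u_\gamma|$ is moderate.

Put $\mathcal S_\theta(\varphi)=p_\theta\varphi-\varphi p_\theta+\varphi J_\theta\varphi$. By \eqref{split} and Proposition~\ref{traces},
\begin{multline}\label{SD}
\mathcal D_\theta R[a,b]=\mathcal S_\theta(\varphi_z)(a,b)-\frac\kappa N\int\tr\big(R[a,v]^TJ_\theta R[v,b]\big)\,dv\\
+O_\prec\Big(\frac{1+\|e_aR\|_2+\|R\iota_b\|_2}{N}\Big).
\end{multline}

\begin{definition}
For $m$ within distance $O(L)$ of $o$, let $dp$ be the edge function $p_m(\gamma\sss o)-p_m(\gamma o)$. Let $\theta^0$ be its restriction to the edges within distance $t$ of $m$, written with shortest words. We denote the correction of $\theta^0$ by $\theta_m$.
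\end{definition}

The element $\theta_m$ is admissible, and it is supported within distance $O(t)$ of $m$. Since $D\,dp=0$ in $\Gamma$, formula \eqref{correction} gives
\[\|\theta_m-dp\|_{3/2}\lesssim t\,\|\theta^0-dp\|_{3/2}\lesssim te^{-t/3}.\]
We have $J_{dp}=J_m$, and $p_{dp}$ differs from $\tilde p_m$ by a constant. The Green functions and $\omega$ decay like $e^{-d/2}$, which is in $L^3(\HH)$. H\"older's inequality therefore yields the following rule.
\begin{itemize}
\item[$(*)$] In a product of $J_{\theta_m}$ with two polynomially bounded kernels, one of which is $G_z$, $G^\pm$, $G^0$ or $\omega$, we may replace $J_{\theta_m}$ by $J_m$ with negligible error. In a commutator we may likewise replace $p_{\theta_m}$ by $\tilde p_m$.
\end{itemize}

For $\eta\le1$, let
\[M(\eta)=1+\sup_{\eta\le y\le1}\ \sup_b\ y\|R_{E+iy}\iota_b\|_2^2 .\]
The quantity inside the supremum is $\operatorname{Im}\varphi_{E+iy}(\bar b,b)$. By the spectral theorem, $M(\eta)\le(\eta'/\eta)M(\eta')$ for $\eta\le\eta'$.

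\begin{proposition}\label{locallaw}
There is $\eta_0>0$ such that for every $\epsilon>0$, uniformly in $N^{-1+\epsilon}\le\eta\le\eta_0$,
\[\|\varphi_{E\pm i\eta}-G_{E\pm i\eta}\|_\tau\prec\frac1{N\eta}.\]
Moreover $M(1/N)\prec1$.
\end{proposition}
\begin{proof}
Put $z=E\pm i\eta$, $M=M(\eta)$, and $\delta=\varphi_z-G_z$. Let $\Lambda(\eta)$ be the larger of the two values of $\|\delta\|_\tau$.

\emph{The random estimate.} By \eqref{elliptic}, $R[v,b]$ and its gradient are $O(1/\eta)$ in operator norm and $O((M/\eta)^{1/2})$ in $\|\cdot\|_2$. Integrating $|\partial_y\varphi_{E\pm iy}(a,b)|\le M/y$ shows that $\|\varphi_z\|_\infty\prec M$. From \eqref{derivative},
\[|\partial\varphi_z(a,b)(\xi)|\prec(M/\eta)^{1/2}\,\eta^{-1}\,\|\xi\|_2 .\]

Let $Y=R[k_x,k_y]$ and $Z=\mathcal S_{\theta_m}(\varphi_z)(k_x,k_y)$. To differentiate the quadratic term of $Z$, we regard $J_{\theta_m}\varphi_z(\cdot,k_y)$ as a combination of test functions with total weight $O_\prec(M)$, and likewise for the other factor. We get
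\[\|Y\|_2|\partial Z(\xi)|\prec M^2\eta^{-2}\|\xi\|_2 .\]
By \eqref{SD}, $\mathcal D_{\theta_m}Y-Z\prec M/(N\eta)$. Corollary~\ref{moments} now gives, for deterministic $M_0\ge1$,
\begin{equation}\label{Zbound}
M(\eta)\prec M_0\quad\Longrightarrow\quad Z\prec\frac{M_0}{N\eta}.
\end{equation}

\emph{The deterministic estimate.} We have $(\Delta-E)\delta=(z-E)\delta+\langle1\rangle-I$, and the same on the right. Proposition~\ref{traces} gives
\[\mathcal E(\delta)\lesssim\eta\Lambda+O_\prec(N^{-1}).\]
Expand $Z$ around $G_z$, using \eqref{radiation} and $(*)$. Replacing $G_z$ by $G^\pm$ in the linear terms costs $O(\eta\Lambda\tau(d(x,y)))$. Thus
\[Z=\mathcal L_m^{\pm\pm}\delta(k_x,k_y)+\delta J_{\theta_m}\delta(k_x,k_y)+O(\eta\Lambda\tau(d(x,y)))+\text{negligible}.\]

In the quadratic term, the integration variable is within $3L/4+O(t)<L$ of both $x$ and $y$. The weight equals $1$ there. By \eqref{elliptic}, this term is at most a moderate multiple of $(\Lambda+\mathcal E(\delta))^2$.

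The kernel $\mathcal L_m^{\pm\pm}\delta$ is Lipschitz in $x,y,m,\eta$ with polynomial constant, so it suffices to control it on a net. We apply Proposition~\ref{stability}, and choose $\eta_0$ small enough to absorb the terms $O(\eta\Lambda)$. On any interval of $\eta$ where $M(\eta)\prec M_0$, we obtain simultaneously for all $\eta$
\begin{equation}\label{quadratic}
\Lambda\le(\log N)^C\Lambda^2+O_\prec\Big(\frac{M_0}{N\eta}\Big).
\end{equation}

\emph{The continuity argument.} For $z\in[-3,-2]$, the series
\[R_z(x,y)=\sum_\gamma G_z(x,\gamma y)\rho(\gamma)\]
converges absolutely, with exponentially small tails. Proposition~\ref{traces} gives $\|\varphi_z-G_z\|_\tau\prec N^{-1}$ there. The values of $\varphi_z-G_z$ are holomorphic on $\CC\setminus[0,\infty)$ and locally bounded, uniformly in $N$ and $\rho$. The two-constants theorem therefore gives $\Lambda(\eta_0)\prec N^{-c}$. Also $M(\eta_0)\lesssim1$.

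Suppose that $M(\eta')\prec1$ and $\Lambda(\eta')\prec N^{-c}$ for some $c>0$. Consider the interval $\max(\eta'N^{-\epsilon/2},N^{-1+\epsilon})\le\eta\le\eta'$. On it we may take $M_0=N^{\epsilon/2}$, so the last term of \eqref{quadratic} is $O_\prec(N^{-\epsilon/2})$. By continuity of $\Lambda$, we get $\Lambda\prec N^{-\epsilon/2}$ on this interval, and hence $M\prec1$.

After finitely many steps, $M(N^{-1+\epsilon})\prec1$. Then \eqref{quadratic} with $M_0=1$ gives the first claim. The second follows from $M(1/N)\le N^\epsilon M(N^{-1+\epsilon})$, since $\epsilon$ is arbitrary.
\end{proof}

For a function $f$ of $\Delta$ we have $\Tr(\hat k^2f)(\Delta)=\int_{\mathcal F}\Tr f(\Delta)[k_x,k_x]\,dx$. Combining this with $M(1/N)\prec1$ and \eqref{weyl} gives
\begin{equation}\label{count}
\sum_j\frac{(1+\lambda_j)^{1/2}}{\tl_j^2+y^2}\prec\frac1y\qquad(1\le y\le N).
\end{equation}

\section{Overlaps of Eigenfunctions}\label{overlaps}

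Let $W=N^{1/4}$ and $\mathcal I=\{j:|\tl_j|\le W\}$. For a matrix $B$ indexed by the eigenvalues, put $|B|^2=\sum_{j,l\in\mathcal I}|B_{jl}|^2$. The overlaps are
\[O_{jl}(x,y)=\psi_j(y)^*\psi_l(x).\]

\begin{proposition}\label{eth}
Uniformly in $x,y\in B(o,L/4)$,
\[\E\,\big|O(x,y)-\omega(x,y)\mathbf 1\big|^2\lesssim N^{-1/13}.\]
The same holds after differentiating once in either variable, and after smoothing either variable by $k$.
\end{proposition}
\begin{proof}
Let $a,b$ be real test functions centred in $B(o,L/4)$, and put
\[A=\iota_be_a-|X|\,\omega(a,b)\,\iota_{k_o}e_{k_o}.\]
Let $\eta=W/N$ and $R^\pm=R_{E\pm i\eta}$. Define
\[T^{\sigma\sigma'}=\eta\langle R^\sigma AR^{\sigma'}\rangle,\qquad Q=\eta^3\|R^+AR^+\|_2^2=\eta\tr(A^*\operatorname{Im}R^+A\operatorname{Im}R^+).\]
Then $Q\prec1$, and $\sum_{j,l\in\mathcal I}|\langle\psi_j,A\psi_l\rangle|^2\le4WQ$. Also
\begin{equation}\label{Q}
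Q=-\frac14\sum_{\sigma,\sigma'}\sigma\sigma'\Big(T^{\sigma\sigma'}(b,a)-|X|\,\omega(a,b)\,T^{\sigma\sigma'}(k_o,k_o)\Big).
\end{equation}
Each bracket in \eqref{Q} would vanish if $T^{\sigma\sigma'}$ were a multiple of $\omega$.

\emph{Bounding $T$ by $Q$.} Fix the signs, and write $T=T^{\sigma\sigma'}$. For $y\ge1$, let $\Pi$ be the spectral projection of $\Delta$ on $[E-y\eta,E+y\eta]$. For a test function $a'$,
\[\|e_{a'}\Pi\|_2^2\lesssim M(\eta)\,y\eta,\qquad\|e_{a'}(1-\Pi)R^\sigma\|_2^2\lesssim\frac{M(\eta)}{y\eta}.\]
Insert $\Pi+(1-\Pi)$ after $e_{a'}$ and use the Cauchy--Schwarz inequality. This gives
\[|T(a',b')|\prec(yQ)^{1/2}+y^{-1/2},\]
simultaneously for all $y$, $a'$ and $b'$.

We have $(\Delta-E)T=\sigma i\eta T+\eta\langle AR^{\sigma'}\rangle$, and a similar identity on the right. The kernel $\langle AR^{\sigma'}\rangle$ is a combination of translates of $\varphi$ tested against $a$ or $k_o$, so it is $O_\prec(1)$. Optimizing in $y$ and using \eqref{elliptic}, we get
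\begin{equation}\label{T}
\|T\|_\infty\prec Q^{1/4}+\eta,\qquad\mathcal E(T)\prec\eta .
\end{equation}

\emph{The equation for $T$.} Apply Proposition~\ref{prop:ibp} with $\theta=\theta_m$, $F=1$, and $Y=\eta\,(R^\sigma AR^{\sigma'})[k_x,k_y]$. This $Y$ is $\eta$ times a combination of two products $Y_1Y_2$ of matrices of the form $R[\cdot,\cdot]$. We differentiate each factor by \eqref{unfold} and apply \eqref{split}. The terms are as follows.
\begin{itemize}
\item The two integrals, and the terms $\gamma=1$ at the outer test functions $k_x,k_y$, give
\[p_\theta T-Tp_\theta+\varphi_{E+\sigma i\eta}J_\theta T+TJ_\theta\varphi_{E+\sigma'i\eta},\]
evaluated at $(k_x,k_y)$.
\item The terms at the inner test functions give $\eta$ times products of two values of $\varphi$, with moderate total weight. They are $O_\prec(\eta)$.
\item The outer terms with $\gamma\ne1$, the transposed terms coming from the sum in \eqref{unfold}, and the term with $\Xi$ are $O_\prec(\eta N^{-1}\|Y_1\|_2\|Y_2\|_2)=O_\prec(N^{-1})$.
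\item By \eqref{elliptic}, $(R^\sigma AR^{\sigma'})[v,k_y]$ and its gradient are $O_\prec(Q^{1/2}\eta^{-3/2}+\eta^{-1/2})$ in $\|\cdot\|_2$, and likewise in the other variable. So the transposed terms coming from the integrals are $O_\prec(Q^{1/2}/W+N^{-1})$.
\end{itemize}
By Proposition~\ref{locallaw}, \eqref{T} and $(*)$, replacing $\varphi$ by $G^\pm$ and $\theta_m$ by $dp$ in the first item costs $O_\prec(Q^{1/4}/W+\eta)$. Hence for every $\epsilon>0$,
\[\mathcal E(\E T)+\mathcal R(\E T)\lesssim N^\epsilon\big(W^{-1}(\E Q)^{1/4}+\eta\big).\]

By Proposition~\ref{stability} and \eqref{Q}, the right side also bounds $\E Q$. Therefore
\[\E Q\lesssim N^{2\epsilon}(W^{-4/3}+\eta),\qquad W\,\E Q\lesssim N^{-1/12+2\epsilon}.\]
That is,
\begin{equation}\label{difference}
\E\,\big|O(a,b)-|X|\,\omega(a,b)\,O(k_o,k_o)\big|^2\lesssim N^{-1/12+2\epsilon}.
\end{equation}

\emph{Normalization.} Take $a=b=k_x$ in \eqref{difference} and integrate over $x\in\mathcal F$. We have $\int_{\mathcal F}O_{jl}(k_x,k_x)\,dx=\hat k(\lambda_j)^2\delta_{jl}$. On $\mathcal I$ we have $\hat k(\lambda_j)=1+O(\eta)$, and $\#\mathcal I\prec W$ by \eqref{count}. So we may replace $|X|\,O(k_o,k_o)$ by $\mathbf 1$ in \eqref{difference}.

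Finally, take $a$ and $b$ to be $k_x$, $k_y$ or their derivatives. The smoothing is removed by dividing by $\hat k(\lambda_j)$ and $\hat k(\lambda_l)$.
\end{proof}

\section{Eigenvalue Statistics}\label{statistics}

\begin{theorem}\label{main}
Let $X$ be a closed orientable hyperbolic surface of genus $g$, and let $E=\frac14+r^2$ with $r>0$. Let $\rho$ be the random representation of $\pi_1(X)$ in $SO(N)$ (with $\beta=1$) or in $U(N)$ (with $\beta=2$). Let $\lambda_j$ be the eigenvalues of the Laplacian twisted by $\rho$. As $N\to\infty$, the point process
\[\sum_j\delta_{N(g-1)\tanh(\pi r)(\lambda_j-E)}\]
converges in distribution, in the vague topology, to the $\mathrm{Sine}_\beta$ process of intensity $1$.
\end{theorem}
\begin{proof}
Put
\[s(\zeta)=\sum_jq_\zeta(\tl_j),\qquad q_\zeta(x)=\frac1{x-\zeta}-\frac{x}{x^2+W}.\]
This is a particle-generated Nevanlinna function. Let $\zeta,\zeta_1,\dots,\zeta_n$ lie in a compact subset of $\CC\setminus\mathbb R$. By \eqref{weyl}, $s(\zeta)$ is bounded by a power of $N$. By \eqref{count},
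\begin{equation}\label{qbounds}
\sum_j|q_\zeta(\tl_j)|\prec1,\qquad\sum_{j\notin\mathcal I}|q_\zeta(\tl_j)|\prec W^{-1}.
\end{equation}

We write $Z\approx Z'$ if $Z-Z'$ is bounded by a power of $N$ and $\E|Z-Z'|=O(N^{-c})$. This relation is preserved under multiplication by polynomially bounded variables which are $O_\prec(1)$. When it holds uniformly, it is also preserved under integration against a moderate weight.

We may fix $m,x,y$, independent of $N$, such that with $a=k_x$ and $b=k_y$,
\[c_*:=\omega J_m\omega(a,b)\ne0 .\]
Otherwise $\mathcal L_m^{++}\omega=\mathcal L_m^{-+}\omega+2\pi i\mathsf n\,\omega J_m\omega$ would always vanish, contrary to Lemma~\ref{kernel}.

Let $z=E+\zeta/N$. We apply Proposition~\ref{prop:ibp} with
\[\theta=\theta_m,\qquad Y=R_z[a,b],\qquad F=\prod_js(\zeta_j).\]
Since $M(1/N)\prec1$, the norms $\|e_aR_z\|_2$ and $\|R_z\iota_b\|_2$ are $O_\prec(N^{1/2})$. So the term with $\Xi$ and the error in \eqref{SD} are $O_\prec(N^{-1/2})$. Three terms remain.

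\emph{The quadratic term.} Let $z_0=E+iW^{1/2}/N$. Then
\[\varphi_z(v,b)-\tfrac12\big(\varphi_{z_0}+\varphi_{\bar z_0}\big)(v,b)=\sum_jq_\zeta(\tl_j)\,O_{jj}(v,b).\]
Since $b$ is smooth, $O_{jj}(v,b)$ and its gradient are bounded uniformly in $j$. We apply Proposition~\ref{locallaw} at $z_0$, Proposition~\ref{eth} to the terms $j\in\mathcal I$, and \eqref{qbounds} to the rest. This gives
\[\varphi_z(v,b)\approx G^0(v,b)+s(\zeta)\,\omega(v,b),\]
uniformly for $v$ within $O(t)$ of $m$. The same holds for the gradient, and for $\varphi_z(a,v)$.

Consider the left side of \eqref{radiation} with $G=G^0+s\omega$, evaluated at $(a,b)$. It is a quadratic polynomial in $s$ with leading coefficient $c_*$. By \eqref{plancherel} it vanishes at $s=\pm i\pi\mathsf n$. Using $(*)$, we conclude that
\begin{equation}\label{first}
\mathcal S_\theta(\varphi_z)(a,b)\approx c_*\big(s(\zeta)^2+\pi^2\mathsf n^2\big).
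\end{equation}

\emph{The transposed term.} Let $\beta=1$. Let $R'$ be the part of $R_z$ carried by the eigenvalues outside $\mathcal I$. Then $\|R'\iota_f\|_2^2\prec N/W$ for every test function $f$. Take $f$ proportional to $(1+\Delta)^2b$ and use the Sobolev inequality. This shows that $R'[v,b]$ and its gradient are $O_\prec((N/W)^{1/2})$ in $\|\cdot\|_2$, and likewise for $a$.

Up to $O_\prec(W^{-1/2})$, the second term of \eqref{SD} is therefore
\[-\kappa\sum_{j,l\in\mathcal I}\frac1{(\tl_j-\zeta)(\tl_l-\zeta)}\int O_{jl}(v,b)\,J_\theta O_{lj}(v,a)\,dv .\]
By Proposition~\ref{eth} and the Cauchy--Schwarz inequality, we may replace each overlap by $\delta_{jl}\omega$. Since $J_m$ is antisymmetric, $\omega J_m\omega(b,a)=-c_*$. Hence
\begin{equation}\label{second}
-\frac\kappa N\int\tr\big(R[a,v]^TJ_\theta R[v,b]\big)\,dv\approx\kappa c_*\,s'(\zeta).
\end{equation}

\emph{The derivative term.} We have $s(\zeta')=\tr\big(R_{E+\zeta'/N}-\frac12R_{z_0}-\frac12R_{\bar z_0}\big)$. As in \eqref{derivative},
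\[\partial s(\zeta')(\theta K)=N\sum_j\Big(\frac1{(\tl_j-\zeta')^2}-\operatorname{Re}\frac1{(\tl_j-iW^{1/2})^2}\Big)\int_\HH\psi_j^*KJ_\theta\psi_j .\]
The integral is at most a moderate multiple of $\|K\|(1+\lambda_j)^{1/2}$.

We take $K=Y$, which has norm $O(N)$. The part of $Y$ carried by the eigenvalues outside $\mathcal I$ has norm $O(N/W)$. By \eqref{count}, we may drop that part, the terms $j\notin\mathcal I$, and the real part in the bracket. Up to $O_\prec(W^{-1/2})$, this leaves
\[N^{-2}\partial s(\zeta')(\theta Y)=\sum_{j,l\in\mathcal I}\frac1{(\tl_j-\zeta')^2(\tl_l-\zeta)}\int O_{jl}(a,v)\,J_\theta O_{lj}(v,b)\,dv .\]
By Proposition~\ref{eth}, this is $\approx c_*\sum_j(\tl_j-\zeta')^{-2}(\tl_j-\zeta)^{-1}$. When $\beta=1$ we have $Y^T=R_z[b,a]$, which gives the same sum with $-c_*$. So
\begin{equation}\label{third}
N^{-2}\partial s(\zeta')(\theta\hat Y)\approx(1+\kappa)\,c_*\,\partial_{\zeta'}\frac{s(\zeta)-s(\zeta')}{\zeta-\zeta'} .
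\end{equation}

Substitute \eqref{first}, \eqref{second} and \eqref{third} into \eqref{eq:ibp}, and divide by $c_*$. We obtain
\begin{multline*}
\E\Big[\big(s(\zeta)^2+\pi^2\mathsf n^2+\kappa s'(\zeta)\big)\prod_js(\zeta_j)\\
+(1+\kappa)\sum_j\partial_{\zeta_j}\frac{s(\zeta)-s(\zeta_j)}{\zeta-\zeta_j}\prod_{l\ne j}s(\zeta_l)\Big]=O(N^{-c}).
\end{multline*}
For $\beta=1,2$ we have $\kappa=(2-\beta)/\beta$ and $1+\kappa=2/\beta$. So Theorem~\ref{BH} applies to $s_N(\zeta)=s(\zeta/\pi\mathsf n)/\pi\mathsf n$, whose poles are the points $\pi\mathsf n\tl_j$. Dividing these by $\pi$ gives the statement.
\end{proof}

The two symmetry classes differ only through the transposed terms in \eqref{casimir}. These are also the terms which distinguish real from complex second-order freeness in \cite{Red}.

Integrating Proposition~\ref{eth} along the diagonal shows that every eigenfunction near $E$ equidistributes.

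\begin{corollary}
In the setting of Theorem~\ref{main},
\[\max_{j:\,|\lambda_j-E|\le N^{-3/4}}\ \int_X\Big|\,|\psi_j(x)|^2-\frac1{|X|}\Big|\,dx\longrightarrow0\]
in probability.
\end{corollary}

\end{document}
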